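\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Variation of the centered maximal function]{On the variation of the centered maximal function in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the discrete centered Hardy-Littlewood maximal operator $M$ satisfies
$$\Var(Mf)\leq (1+2\log 2)\Var(f)$$
for every $f:\Z\to\R$ of bounded variation, and that the same inequality holds on the real line. In both settings this replaces Kurka's constant $240004$ by $2.386\ldots$; the conjectured constant $1$ remains open. For $1<p<\infty$ the method gives
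$$\|(Mf)'\|_p\leq (1+2\log 2)^{1/p}\,\|f'\|_p.$$
We also show that no such variation bound holds uniformly over even decreasing convolution kernels, which disproves a conjecture of Carneiro and Weigt.
\end{abstract}

\maketitle

\section{Introduction}

A single average cannot increase the variation of a function, but a supremum of averages may have peaks where the function has none. Deciding how much oscillation is created in this way is a basic problem in the regularity theory of maximal operators. This theory began with Kinnunen's proof \cite{Ki} that the Hardy-Littlewood maximal operator is bounded on $W^{1,p}$ for $p>1$. The endpoint $p=1$ was raised by Haj\l asz and Onninen \cite{HO}, and for centered balls in higher dimensions it is the subject of the recent preprints \cite{OAI} and \cite{Lo}.

Here we work in dimension one. For $f\in L^1_{loc}(\R)$ the {\it centered} maximal function is
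\begin{equation*}
\cM f(x)=\sup_{t>0}\frac{1}{2t}\int_{x-t}^{x+t}|f(y)|\dd y,
\end{equation*}
and we ask for the best constant in
\begin{equation}\label{cont}
\Var(\cM f)\leq C\Var(f),
\end{equation}
where $\Var(f)$ is the supremum of $\sum_i|f(x_i)-f(x_{i-1})|$ over all $x_0<\dots<x_k$. For the {\it non-centered} operator the answer is known: Tanaka \cite{Ta} obtained $C=2$ on $W^{1,1}(\R)$, and Aldaz and P\'erez L\'azaro \cite{AP} obtained the sharp value $C=1$. The centered operator is harder, because its local maxima need not touch the graph of $|f|$. Kurka \cite{Ku} proved \eqref{cont} with $C=240004$, and this is the constant recorded in the recent account \cite{CW}. The value $C=1$ is conjectured. Bilz and Weigt \cite{BW} established it for nonnegative $f$ that equal either $0$ or $\cM f$ at almost every point, and in particular for characteristic functions.

\subsection{The discrete setting}
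For $f:\Z\to\R$ we write
\begin{equation*}
f'(n)=f(n+1)-f(n),\qquad \Var(f)=\sum_{n\in\Z}|f'(n)|,
\end{equation*}
and, for integers $r\geq 0$,
\begin{equation*}
A_rf(n)=\frac{1}{2r+1}\sum_{k=-r}^{r}f(n+k),\qquad Mf(n)=\sup_{r\geq 0}A_r|f|(n).
\end{equation*}
Bober, Carneiro, Hughes and Pierce \cite{BCHP} proved the sharp variation bound for the discrete non-centered operator. For the centered one they showed that $\Var(Mf)\leq\left(2+\frac{146}{315}\right)\|f\|_{\ell^1(\Z)}$, as a step toward the following problem.

\medskip
\noindent{\bf Question B} (\cite{BCHP}): Does $\Var(Mf)\leq\Var(f)$ hold for all $f:\Z\to\R$ of bounded variation?
\medskip

Madrid \cite{Ma} lowered the constant in the $\ell^1$-bound to its sharp value $2$. Temur \cite{Te} adapted Kurka's method to obtain $\Var(Mf)\leq C\Var(f)$ with a very large $C$. Bilz and Weigt \cite{BW} showed that any constant valid in \eqref{cont} is also valid on $\Z$, so that one may take $C=240004$ here as well.

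Our main result is the following. We write $f(\pm\infty)$ for the limits of $f$ at $\pm\infty$.

\begin{theorem}\label{thm1}
Let $f:\Z\to\R$ be a function of bounded variation. Then
\begin{equation}\label{main}
\Var(Mf)\leq(1+2\log 2)\Var(f).
\end{equation}
More precisely,
\begin{equation}\label{main2}
\Var(Mf)\leq \Var(f)+2\log 2\,\Big(\Var(f)-2\|f\|_{\ell^\infty(\Z)}+|f(-\infty)|+|f(\infty)|\Big).
\end{equation}
\end{theorem}

Theorem \ref{thm1} does not settle Question B. It places the best constant between $1$ and $1+2\log2=2.386\ldots$, the lower bound coming from the characteristic function of a point, for which \eqref{main2} is an equality.

The proof is short and does not rely on \cite{Ku} or \cite{Te}. We admit the radii $r=1,2,3,\ldots$ one at a time and follow the variation of the truncated maximal function. Rather than estimate the increments separately, we multiply the $r$-th increment by $r+\frac12$ and estimate the partial sums. At each point such a sum is controlled by one radius alone. This separates the scales, and each scale can then be handled by moving toward the largest nearby value of $|f|$.

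Two ingredients have precedents. Comparing averages over nested intervals with a common endpoint is a standard device, used in \cite{BCHP}, \cite{Ma} and \cite{BW}. Counting only the increases on one part of an interval and only the decreases on the other appears in \cite[Section 3]{CW}.

Centered averages preserve affine functions, and this turns the estimate behind Theorem \ref{thm1} into an estimate for every exponent.

\begin{theorem}\label{thm2}
Let $1<p<\infty$ and let $f:\Z\to\R$ be a bounded function with $f'\in\ell^p(\Z)$. Then
\begin{equation*}
\|(Mf)'\|_{\ell^p(\Z)}\leq(1+2\log2)^{1/p}\,\|f'\|_{\ell^p(\Z)}.
\end{equation*}
\end{theorem}

\subsection{The continuous setting}
Both theorems pass to the real line with no loss.

\begin{theorem}\label{thm3}
If $f:\R\to\R$ has bounded variation, then
\begin{equation*}
\Var(\cM f)\leq(1+2\log2)\Var(f).
\end{equation*}
If $1<p<\infty$ and $f\in W^{1,p}(\R)$, then
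\begin{equation*}
\|(\cM f)'\|_{L^p(\R)}\leq(1+2\log2)^{1/p}\,\|f'\|_{L^p(\R)}.
\end{equation*}
\end{theorem}

Kinnunen's argument gives the second inequality with the $L^p$-norm of $\cM$ as the constant. That norm is at least $p/(p-1)$; see \cite{Ma2} and \cite{CHMNW}. Since $1+2\log2<e$ and $e^{1/p}<p/(p-1)$, our constant is smaller for every $p$. The sharp constant for the non-centered operator was recently found by Liao, Madrid and Palsson \cite{LMP}.

One might hope to reach $C=1$ by an argument that uses only the symmetry and monotonicity of the averaging kernel. Let $\varphi\geq0$ be even, non-increasing on $[0,\infty)$ and of integral $1$, and put
$$\varphi_t(x)=t^{-1}\varphi(x/t),\qquad \cM_\varphi f(x)=\sup_{t>0}\,(|f|*\varphi_t)(x).$$
Carneiro and Weigt \cite[Conjecture 1.1]{CW} conjectured that $\Var(\cM_\varphi f)\leq\Var(f)$ for all such $\varphi$ and all $f$ of bounded variation, and proved this when $f$ is a characteristic function. For the Gauss and Poisson kernels it is a theorem of Carneiro and Svaiter \cite{CS}. In general it fails, even with a larger constant.

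\begin{theorem}\label{thm4}
For every $C>0$ there exist $K>1$ and a function $f:\R\to[0,\infty)$ of bounded variation such that the kernel
$$\varphi=\frac38\,\chi_{[-1,1]}+\frac{1}{8K}\,\chi_{[-K,K]}$$
satisfies $\Var(\cM_\varphi f)>C\Var(f)$.
\end{theorem}

\section{Proof of Theorem \ref{thm1}}

Write $x_+=\max\{x,0\}$ and $x_-=\max\{-x,0\}$. For $g:\Z\to\R$ we consider the positive variation and the truncated maximal function without absolute values,
\begin{equation*}
\Var^+(g)=\sum_{n\in\Z}\big(g'(n)\big)_+,\qquad S_rg(n)=\max_{0\leq k\leq r}A_kg(n).
\end{equation*}
A {\it valley} of $g$ at level $\lambda\in\R$ is a nonempty finite set $\{c+1,\ldots,c+m\}$ of consecutive integers on which $g\leq\lambda$, such that
$$g(c)>\lambda\quad\text{and}\quad g(c+m+1)>\lambda.$$
Let $G(\lambda)$ be the number of valleys at level $\lambda$, and set
$$\Gamma(g)=\int_{\R}G(\lambda)\dd\lambda.$$
The last point $n$ of a valley satisfies $g(n)\leq\lambda<g(n+1)$, and hence
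\begin{equation}\label{Gamma}
\Gamma(g)\leq\Var^+(g).
\end{equation}
The following estimate is the source of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}.

\begin{proposition}\label{prop}
Let $g:\Z\to\R$ satisfy $\Var^+(g)<\infty$ and $g''(n)\to0$ as $|n|\to\infty$. Then, for every $N\geq1$,
\begin{equation*}
\Var^+(S_Ng)\leq\Var^+(g)+2\log2\cdot\Gamma(g).
\end{equation*}
\end{proposition}

Fix such a function $g$, and abbreviate
$$u_r=S_rg,\qquad v_r=\Var^+(u_r),\qquad \rho_r=r+\tfrac12.$$
Thus $g=u_0\leq u_1\leq u_2\leq\cdots$. Since $u_r'\leq\max_{k\leq r}A_k(g')$, we have $(u_r')_+\leq\sum_{k\leq r}A_k\big((g')_+\big)$, so each $v_r$ is finite. For $s\geq1$ define
\begin{align*}
U_s(n)&=\sum_{r=1}^{s}\rho_r\Big\{\big(u_r'(n)\big)_+-\big(u_{r-1}'(n)\big)_+\Big\},\\
D_s(n)&=\sum_{r=1}^{s}\rho_r\Big\{\big(u_r'(n)\big)_--\big(u_{r-1}'(n)\big)_-\Big\},\\
Q_s(n)&=\sum_{r=1}^{s}\rho_r\big\{u_r(n)-u_{r-1}(n)\big\}.
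\end{align*}
The function $U_s$ is absolutely summable, and
\begin{equation}\label{UDQ}
U_s(n)-D_s(n)=Q_s(n+1)-Q_s(n),\qquad Q_s(n)\geq0.
\end{equation}
We also need the largest values of $g$ on either side of the pair $\{n,n+1\}$, and on the pair itself:
\begin{gather*}
L_s(n)=\max_{n-s\leq k\leq n}g(k),\qquad R_s(n)=\max_{n+1\leq k\leq n+1+s}g(k),\\
\mu(n)=\max\{g(n),g(n+1)\}.
\end{gather*}
Our first lemma explains the choice of the weights $\rho_r$.

\begin{lemma}\label{lem1}
For all $s\geq1$ and $n\in\Z$,
\begin{equation*}
U_s(n)\leq\big(R_s(n)-\mu(n)\big)_+\quad\text{and}\quad D_s(n)\leq\big(L_s(n)-\mu(n)\big)_+.
\end{equation*}
\end{lemma}

\begin{proof}
The reflection $k\mapsto2n+1-k$ exchanges the two assertions, so we prove the first. Put $x_r=(u_r'(n))_+$. If $x_r\leq x_{r-1}$ for all $1\leq r\leq s$, then $U_s(n)\leq0$ and we are done. Otherwise let $t$ be the largest index in $\{1,\ldots,s\}$ with $x_t>x_{t-1}$. Dropping the terms with $r>t$ and summing by parts, we get
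\begin{equation}\label{abel}
U_s(n)\leq\sum_{r=1}^{t}\rho_r(x_r-x_{r-1})=\rho_tx_t-\sum_{r=1}^{t-1}x_r-\tfrac32x_0\leq\rho_tx_t-x_0.
\end{equation}

Since $x_t>x_{t-1}\geq0$, we have $x_t=u_t'(n)>u_{t-1}'(n)$. Together with $u_t(n)\geq u_{t-1}(n)$ this gives $u_t(n+1)>u_{t-1}(n+1)$, and therefore $u_t(n+1)=A_tg(n+1)$. Removing the last two points from the interval with center $n+1$ and radius $t$ leaves the interval with center $n$ and radius $t-1$. Hence
\begin{align*}
(2t+1)\,u_t(n+1)&=(2t-1)A_{t-1}g(n)+g(n+t)+g(n+t+1)\\
&\leq(2t-1)\,u_t(n)+2R_s(n).
\end{align*}
Subtracting $(2t+1)u_t(n)$ and dividing by $2$, we find
$$\rho_tx_t\leq R_s(n)-u_t(n)\leq R_s(n)-g(n).$$
The lemma now follows from \eqref{abel}, because $g(n)+x_0=\mu(n)$.
\end{proof}

The next step is to use \eqref{UDQ} to obtain, at each point, the smaller of the two bounds in Lemma \ref{lem1}. Define
\begin{equation*}
w_s(n)=\Big(\min\{L_s(n),R_s(n)\}-\mu(n)\Big)_+,\qquad W_s=\sum_{n\in\Z}w_s(n).
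\end{equation*}

\begin{lemma}\label{lem2}
For every $s\geq1$,
\begin{equation*}
\sum_{r=1}^{s}\rho_r(v_r-v_{r-1})\leq W_s.
\end{equation*}
\end{lemma}

\begin{proof}
The left-hand side equals $\sum_nU_s(n)$. Let
$$E=\{n\in\Z:L_s(n)\leq R_s(n)\}.$$
If $n\notin E$, Lemma \ref{lem1} gives $U_s(n)\leq w_s(n)$. If $n\in E$, it gives $D_s(n)\leq w_s(n)$, and then \eqref{UDQ} yields $U_s(n)\leq w_s(n)+Q_s(n+1)-Q_s(n)$. For every integer $B\geq1$ we thus have
\begin{equation}\label{blocks}
\sum_{|n|\leq B}U_s(n)\leq W_s+\sum_{n\in E,\ |n|\leq B}\big\{Q_s(n+1)-Q_s(n)\big\}.
\end{equation}
Split $E\cap[-B,B]$ into maximal blocks $\{a,\ldots,b-1\}$ of consecutive integers. Such a block contributes $Q_s(b)-Q_s(a)\leq Q_s(b)$ to the last sum.

We claim that $Q_s(b)=0$ whenever $b\leq B$. In this case $b-1\in E$ and $b\notin E$. Put
$$\alpha=\max_{b-s\leq k\leq b-1}g(k),\qquad\beta=\max_{b+1\leq k\leq b+s}g(k).$$
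Then
\begin{align*}
\alpha&\leq L_s(b-1)\leq R_s(b-1)=\max\{g(b),\beta\},\\
\beta&\leq R_s(b)<L_s(b)=\max\{g(b),\alpha\}.
\end{align*}
If $\beta>g(b)$, the first line gives $\alpha\leq\beta$ and the second gives $\beta<\alpha$, which is impossible. So $\beta\leq g(b)$, and the first line shows that $\alpha\leq g(b)$ as well. Thus $g(b)$ is the largest value of $g$ on $[b-s,b+s]$. It follows that $u_r(b)=g(b)$ for all $r\leq s$, which proves the claim.

The last sum in \eqref{blocks} is therefore at most $Q_s(B+1)$. For fixed $r$, the function $A_rg-g$ is a finite linear combination of translates of $g''$, so it tends to $0$ at infinity. Hence $Q_s(B+1)\to0$ as $B\to\infty$, and the lemma follows.
\end{proof}

It remains to sum over the scales. Let
\begin{equation*}
\omega_s=\frac1{\rho_s}-\frac1{\rho_{s+1}}>0,\qquad\text{so that}\qquad\sum_{s\geq r}\omega_s=\frac1{\rho_r}.
\end{equation*}

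\begin{lemma}\label{lem3}
We have
\begin{equation*}
\sum_{s=1}^{\infty}\omega_sW_s\leq2\log2\cdot\Gamma(g).
\end{equation*}
\end{lemma}

\begin{proof}
The number $w_s(n)$ is the measure of the set of $\lambda$ for which
\begin{equation}\label{level}
\mu(n)\leq\lambda<\min\{L_s(n),R_s(n)\}.
\end{equation}
By Tonelli's theorem it suffices to show, for each fixed $\lambda$, that the sum of $\omega_s$ over all pairs $(n,s)$ satisfying \eqref{level} is at most $2\log2\cdot G(\lambda)$.

If \eqref{level} holds, then $n$ and $n+1$ lie in one valley $\{c+1,\ldots,c+m\}$ at level $\lambda$, with $c\geq n-s$ and $c+m+1\leq n+1+s$. Writing $n=c+j$, we have $1\leq j\leq m-1$ and $s\geq\max\{j,m-j\}$. The pairs $(n,s)$ attached to this valley therefore contribute at most
\begin{equation*}
\sum_{j=1}^{m-1}\frac{1}{\max\{j,m-j\}+\frac12}\leq2\sum_{m/2\leq j\leq m-1}\frac1{j+\frac12}\leq2\int_{m/2}^{m}\frac{\dd x}{x}=2\log2.
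\end{equation*}
Here we used the inequality $(j+\frac12)^{-1}\leq\int_j^{j+1}x^{-1}\dd x$, which holds by convexity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Let $e_0=0$ and $e_s=\sum_{r=1}^{s}\rho_r(v_r-v_{r-1})$. Summation by parts and Lemma \ref{lem2} give
\begin{equation*}
v_N-v_0=\sum_{r=1}^{N}\frac{e_r-e_{r-1}}{\rho_r}=\sum_{s=1}^{N-1}\omega_se_s+\frac{e_N}{\rho_N}\leq\sum_{s=1}^{N-1}\omega_sW_s+W_N\sum_{s\geq N}\omega_s.
\end{equation*}
Since $W_s$ is non-decreasing in $s$, the right-hand side is at most $\sum_{s\geq1}\omega_sW_s$, and Lemma \ref{lem3} applies.
\end{proof}

We can now prove Theorem \ref{thm1}. Let $g=|f|$, so that $\Var(g)\leq\Var(f)$. The function $g$ has finite limits at $\pm\infty$, hence satisfies the hypotheses of Proposition \ref{prop}, and $S_Ng$ has the same limits. For $h=g$ and for $h=S_Ng$ we therefore have
$$\Var(h)=2\Var^+(h)-g(\infty)+g(-\infty),$$
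and the proposition gives
$$\Var(S_Ng)\leq\Var(g)+4\log2\cdot\Gamma(g).$$
As $N\to\infty$, the functions $S_Ng$ converge pointwise to the bounded function $Mf$. By Fatou's lemma,
\begin{equation}\label{final}
\Var(Mf)\leq\Var(g)+4\log2\cdot\Gamma(g).
\end{equation}

To compute $\Gamma(g)$, let $H=\sup g$ and take $\lambda<H$ different from $g(\pm\infty)$. Count the integers $n$ for which exactly one of $g(n)$, $g(n+1)$ exceeds $\lambda$. There are two for each valley, one more if $g(-\infty)<\lambda$, and one more if $g(\infty)<\lambda$. For $\lambda\geq H$ there are no such integers and no valleys. Integrating in $\lambda$, we obtain
\begin{equation*}
\Var(g)=2\Gamma(g)+\big(H-g(-\infty)\big)+\big(H-g(\infty)\big).
\end{equation*}
Inserting this in \eqref{final} and using $\Var(g)\leq\Var(f)$ proves \eqref{main2}, and \eqref{main} follows.

\section{Proof of Theorem \ref{thm2}}

From now on let $C_0=1+2\log2$. Put $g=|f|$, so that $|g'|\leq|f'|$ and $g'(n)\to0$ as $|n|\to\infty$. For $c>0$ consider
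$$g_c(n)=g(n)-cn.$$
Then $(g_c')_+=(g'-c)_+$ has finite support, and $g_c''=g''$ tends to $0$ at infinity. Since the averages are centered, $S_Ng_c(n)=S_Ng(n)-cn$. Proposition \ref{prop} and \eqref{Gamma}, applied to $g_c$, give
\begin{equation*}
\sum_{n\in\Z}\big((S_Ng)'(n)-c\big)_+\leq C_0\sum_{n\in\Z}\big(g'(n)-c\big)_+.
\end{equation*}
Applying this to $n\mapsto g(-n)$, we get the same inequality with both derivatives replaced by their negatives. The sum of the two inequalities is
\begin{equation}\label{major}
\sum_{n\in\Z}\big(|(S_Ng)'(n)|-c\big)_+\leq C_0\sum_{n\in\Z}\big(|g'(n)|-c\big)_+.
\end{equation}
For $x\geq0$ and $p>1$ we have
$$x^p=p(p-1)\int_0^\infty(x-c)_+\,c^{p-2}\dd c.$$
Integrating \eqref{major} against $p(p-1)c^{p-2}\dd c$ thus gives
$$\|(S_Ng)'\|_{\ell^p(\Z)}^p\leq C_0\|g'\|_{\ell^p(\Z)}^p\leq C_0\|f'\|_{\ell^p(\Z)}^p.$$
We conclude by letting $N\to\infty$ and using Fatou's lemma.

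\section{Proof of Theorem \ref{thm3}}

Replacing $f$ by $|f|$, we may assume that $f\geq0$, and in the Sobolev case we take the continuous representative. In both cases $f$ is bounded and has one-sided limits $f(x\pm)$ at every point. For $\delta>0$ define $f_\delta:\Z\to\R$ by
\begin{equation*}
f_\delta(n)=\int_{-1/2}^{1/2}f\big(\delta(n+\theta)\big)\dd\theta.
\end{equation*}
Then $A_rf_\delta(n)$ is the average of $f$ over the interval with center $\delta n$ and radius $\delta(r+\frac12)$. For $x\in\R$ let
$$n_\delta(x)=\begin{cases}\lfloor x/\delta\rfloor&\text{if }f(x-)\leq f(x+),\\ \lceil x/\delta\rceil&\text{otherwise.}\end{cases}$$

\begin{lemma}\label{lem4}
For every $x\in\R$ we have $Mf_\delta(n_\delta(x))\to\cM f(x)$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Put $y=\delta n_\delta(x)$, so that $|y-x|<\delta$. For each $t>0$ we can choose integers $r=r(\delta)$ with $\delta(r+\frac12)\to t$. This shows that the lower limit is at least $\cM f(x)$.

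For the upper limit we use $Mf_\delta(n_\delta(x))\leq\cM f(y)$. By symmetry assume that $f(x-)\leq f(x+)$, so that $y\leq x$. Given $\varepsilon>0$, choose $\eta>0$ such that $f\leq f(x-)+\varepsilon$ on $(x-2\eta,x)$ and $f\leq f(x+)+\varepsilon$ on $(x,x+2\eta)$, and let $\delta<\eta$. An interval with center $y$ and radius $t\leq\eta$ has at least half of its length to the left of $x$. The average of $f$ over it is therefore at most
$$\tfrac12\big(f(x-)+f(x+)\big)+\varepsilon\leq\cM f(x)+\varepsilon.$$
For $t>\eta$, the averages of radius $t$ about $y$ and about $x$ differ by at most $\delta\|f\|_\infty/\eta$. Letting $\delta\to0$ and then $\varepsilon\to0$ finishes the proof.
\end{proof}

Fix $x_0<\dots<x_k$ and write $n_i=n_\delta(x_i)$. For small $\delta$ these integers are strictly increasing. If $f$ has bounded variation, then
$$\Var(f_\delta)\leq\int_{-1/2}^{1/2}\sum_{n\in\Z}\big|f(\delta(n+1+\theta))-f(\delta(n+\theta))\big|\dd\theta\leq\Var(f).$$
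By Lemma \ref{lem4} and Theorem \ref{thm1},
$$\sum_{i=1}^k|\cM f(x_i)-\cM f(x_{i-1})|\leq\liminf_{\delta\to0}\Var(Mf_\delta)\leq C_0\Var(f),$$
which is the first assertion.

If $f\in W^{1,p}(\R)$, H\"older's inequality gives
$$\|f_\delta'\|_{\ell^p(\Z)}^p\leq\delta^{p-1}\int_{-1/2}^{1/2}\sum_{n\in\Z}\int_{\delta(n+\theta)}^{\delta(n+1+\theta)}|f'(y)|^p\dd y\dd\theta=\delta^{p-1}\|f'\|_{L^p(\R)}^p.$$
Another application of H\"older's inequality, followed by Theorem \ref{thm2}, yields
$$\sum_{i=1}^k\frac{|Mf_\delta(n_i)-Mf_\delta(n_{i-1})|^p}{(\delta n_i-\delta n_{i-1})^{p-1}}\leq\delta^{1-p}\|(Mf_\delta)'\|_{\ell^p(\Z)}^p\leq C_0\|f'\|_{L^p(\R)}^p.$$
Letting $\delta\to0$, we arrive at
\begin{equation}\label{riesz}
\sum_{i=1}^k\frac{|\cM f(x_i)-\cM f(x_{i-1})|^p}{(x_i-x_{i-1})^{p-1}}\leq C_0\|f'\|_{L^p(\R)}^p.
\end{equation}
A theorem of F. Riesz \cite[Chapter IX, \S4]{Na} states that, if $p>1$ and these sums for a function $h$ are at most $A$ for all $x_0<\dots<x_k$, then $h$ is locally absolutely continuous and $\int|h'|^p\leq A$. Thus \eqref{riesz} gives the second assertion.

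\section{Proof of Theorem \ref{thm4}}

For a bounded measurable function $h$ let $a_h(x,t)$ be its average over $[x-t,x+t]$. For the kernel in the theorem,
$$(h*\varphi_t)(x)=\tfrac34\,a_h(x,t)+\tfrac14\,a_h(x,Kt).$$
We shall place a pattern at scale $K$ that penalizes the values of $t$ close to odd integers. Under this penalty a single dipole creates logarithmically large variation, and many dipoles can share the cost of one pattern.

Let $d=\chi_{[0,1)}-\chi_{[-1,0)}$ and $\Lambda(x)=(1-|x|)_+$. Then $\Var(d)=4$ and
\begin{equation}\label{dipole}
a_d(x,t)=\frac{\Lambda(x-t)-\Lambda(x+t)}{2t}.
\end{equation}
Fix an integer $J\geq1$, put $T=8J$, and define
\begin{gather*}
h(x)=\sum_{k=1}^{3J}d(x-kT),\qquad q(x)=\sum_{i=1}^{J}d(x+2i+1),\\
f(x)=4+h(x)-3q(x/K).
\end{gather*}
Since $|h|\leq1$ and $|q|\leq1$, we have $f\geq0$. Moreover $\Var(f)\leq24J$. By \eqref{dipole},
\begin{equation}\label{penalty}
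a_q(0,t)=\frac1{2t}\sum_{i=1}^{J}\Lambda(2i+1-t)\geq0.
\end{equation}
For $|y|\leq1$ and all $t>0$ we have $|a_q(y,t)-a_q(0,t)|\leq|y|$. Indeed, both averages vanish if $t\leq1$, because $q=0$ on $[-2,\infty)$, and for $t>1$ their difference is at most $|y|/t$.

Consider the points $x=kT+j$, where $1\leq k\leq3J$ and $2\leq j\leq2J+1$ are integers. They lie in $(0,27J^2]$. Set $\eta=27J^2/K$, and take $K$ so large that $6\eta\leq1/(16J)$. For every $t>0$,
$$(f*\varphi_t)(x)=4+\tfrac34a_h(x,t)+\tfrac14a_h(x,Kt)-\tfrac94a_q\big(\tfrac xK,\tfrac tK\big)-\tfrac34a_q\big(\tfrac xK,t\big),$$
and this differs by at most $3\eta$ from $4+F(x,t)$, where
\begin{equation*}
F(x,t)=\tfrac34\big\{a_h(x,t)-a_q(0,t)\big\}+\tfrac14a_h(x,Kt)-\tfrac94a_q\big(0,\tfrac tK\big).
\end{equation*}

\medskip
\noindent{\it Case 1. $j$ is even.} Take $t=j$. By \eqref{dipole} and \eqref{penalty}, we have $a_h(x,j)=1/(2j)$ and $a_q(0,j)=0$. Also $a_q(0,j/K)=0$, since $j/K\leq1$, and $a_h(x,Kj)=0$, since this interval contains the support of $h$. Hence
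\begin{equation}\label{even}
\cM_\varphi f(x)\geq4+\frac3{8j}-3\eta.
\end{equation}

\medskip
\noindent{\it Case 2. $j$ is odd.} For every $\tau>0$, \eqref{dipole} gives
$$a_h(x,\tau)\leq\frac1{2\tau}\sum_{l=1}^{3J}\Lambda\big(j-\tau+(k-l)T\big)\leq\frac{\Lambda(j-\tau)}{2\tau}+\frac1{2T},$$
because at most one term with $l\neq k$ is nonzero, and only when $\tau>T$. The quantity $\Lambda(j-\tau)/(2\tau)$ is at most $a_q(0,\tau)$, by \eqref{penalty}, and it is also at most $1/(2j)$. We use the first bound for $\tau=t$ and the second for $\tau=Kt$, and drop the last term of $F$, which is not positive. This shows that $F(x,t)\leq1/(8j)+1/(2T)$ for all $t>0$. Hence
\begin{equation}\label{odd}
\cM_\varphi f(x)\leq4+\frac1{8j}+\frac1{16J}+3\eta.
\end{equation}

\medskip
From \eqref{even} and \eqref{odd} we obtain, for $1\leq k\leq3J$ and $1\leq i\leq J$,
$$\cM_\varphi f(kT+2i)-\cM_\varphi f(kT+2i+1)\geq\frac1{8i}-\frac1{8J}.$$
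These pairs of points bound disjoint intervals. Summing over $k$ and $i$, we get
$$\Var(\cM_\varphi f)\geq\frac{3J}{8}\Big(\sum_{i=1}^{J}\frac1i-1\Big)\geq\frac1{64}\Big(\sum_{i=1}^{J}\frac1i-1\Big)\Var(f).$$
As $J$ is arbitrary, the theorem follows.

\section*{Remarks}

Question B asks whether the term $4\log2\cdot\Gamma(g)$ can be removed from \eqref{final}, and we have not been able to decide this. Our argument discards information in two main places. In Lemma \ref{lem1} the two values $g(n+t)$ and $g(n+t+1)$ are replaced by a maximum over half of a window. In Lemma \ref{lem2} we drop the terms $-Q_s(a)$, which record how far the maximal function has filled in the valleys. Theorem \ref{thm4} shows that a positive answer must use more about the Hardy-Littlewood kernel than its symmetry and monotonicity.

\end{document}
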